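\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\newcommand{\BA}{\mathbb A}\newcommand{\BF}{\mathbb F}\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}\newcommand{\BZ}{\mathbb Z}\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\sP}{\mathscr P}\newcommand{\sQ}{\mathscr Q}\newcommand{\sS}{\mathscr S}
\newcommand{\sY}{\mathscr Y}\newcommand{\fB}{\mathfrak B}
\DeclareMathOperator{\BT}{BT}\DeclareMathOperator{\Syn}{Syn}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hdg}{Hdg}\DeclareMathOperator{\Fil}{Fil}
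\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}\DeclareMathOperator{\tfib}{tfib}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Geometric origin of torsion $F$-gauges]{On the geometric origin of torsion $F$-gauges and of the objects of $\BT_n^G\otimes\BF_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a smooth scheme over a perfect field of characteristic $p$, and let $N$ be a coherent $F$-gauge on $S$ killed by $p^n$. We prove that Zariski-locally on $S$, a twist of $N$ is a direct summand of the cohomology modulo $p^n$ of a smooth projective family over $S$. There is no restriction on $p$, on $\dim S$, or on the weights of $N$.

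For $n=1$ this is a converse to Katz's theorem relating the $p$-curvature to the Kodaira--Spencer map. It also gives a geometric realization of the objects of Drinfeld's stacks $\BT_n^G\otimes\BF_p$ for every $G$, including the types $E_6$ and $E_7$.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $k$ is a perfect field of characteristic $p>0$ and $n$ is a positive integer. Tensor products involving complexes are derived, and so are limits and colimits of complexes.

\subsection{The goal}
Let $G$ be a smooth affine group scheme with a $1$-bounded $\BG_m$-action. Drinfeld \cite{Dr} defined an analog $\BT_n^G$ of the stack of $n$-truncated Barsotti--Tate groups. His motivation came from Shimura varieties of type $E_7$. For $n=1$ and a smooth $\BF_p$-scheme $S$, his definition lists the structures carried by the de Rham cohomology of a well behaved family over $S$: two filtrations, the Cartier isomorphism, and a connection satisfying Katz's formula for the $p$-curvature. For general $n$, an object of $\BT_n^G(S)$ is a torsor on the stack
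\[
\sS:=S^{\Syn}\otimes\BZ/p^n\BZ .
\]
Quasi-coherent sheaves on $\sS$ are called $F$-gauges modulo $p^n$.

Do these objects come from geometry? For $G=GL(d)$ they are truncated Barsotti--Tate groups by Gardner--Madapusi \cite{GM}, and such a group embeds Zariski-locally into an abelian scheme by Raynaud's theorem \cite[Thm.~3.1.1]{BBM}. For $E_6$ and $E_7$ no faithful representation has weights in $\{0,1\}$, so this argument does not apply.

We prove that the answer is yes for all $G$ and $n$. In fact, \emph{every} coherent sheaf on $\sS$ is, Zariski-locally on $S$ and up to a twist, a direct summand of the cohomology of a smooth projective $S$-scheme. This is Theorem~\ref{t:main}. It realizes the connection, the filtrations and the Frobenius simultaneously.

The family depends on $n$, and we do not claim that the projector is given by an algebraic cycle. So we do not construct a family of motives with rational coefficients over an exceptional Shimura variety.

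\subsection{Historical remarks}
The constraints on Gauss--Manin connections in characteristic $p$ were found by Katz \cite{K70,K72}; the theory of $F$-gauges \cite{B} incorporates them. In weights $\{0,1\}$, torsion $F$-gauges are related to finite flat group schemes in \cite{GM,MM}. The Godeaux--Serre construction \cite{Se} has been used to produce varieties and families with prescribed pathologies or numerical invariants, see \cite{ABM,DP,Ko}. Theorem~\ref{t:main} prescribes the whole $F$-gauge, in arbitrary weights.

Several ideas of the proof are borrowed. In \S\ref{s:EM} we use the Eilenberg--Moore construction (cf.~\cite{Dw}) in the way it is used to show that unipotent fundamental groups are motivic \cite{DG}. We also use abelian schemes like those of Moret-Bailly \cite{MB}. In \S\ref{s:pure} we replace a diagram by an arrangement of subvarieties, in the spirit of \cite{KK}, and then find the cohomology of the arrangement inside that of a smooth space, as in the theory of moment-angle manifolds \cite{BM}. Appendix~\ref{s:GS} is a variant of the approximation theorem of Antieau--Bhatt--Mathew \cite{ABM}.

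\subsection{Structure of the article}
In \S\ref{s:rec} we collect facts about $F$-gauges. The main theorem and its corollaries are formulated in \S\ref{s:main}.

The proof has three steps. In \S\ref{s:pres} we present an arbitrary $F$-gauge by means of infinitesimal $S$-schemes and formal sums of morphisms between them. In \S\ref{s:EM} we replace these singular schemes by a finite diagram of smooth projective ones. In \S\ref{s:pure} and Appendix~\ref{s:GS} we replace the diagram by a single smooth projective scheme. The steps are combined in \S\ref{s:proof}.

\section{Recollections on $F$-gauges}\label{s:rec}
Except in \S\ref{ss:thm}--\ref{ss:cor}, we assume that $S=\Spec A$ is \'etale over $\Spec k[x_1,\dots,x_d]$. The facts in \S\ref{ss:chart}--\ref{ss:H} are standard; see \cite[Ch.~3--5]{B}, \cite[\S8]{BMS}, and \cite{BL}.

\subsection{A chart of $\sS$}\label{ss:chart}
Let $R$ be the perfection of $A$ and $T:=\Spec R$. Put
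\[
\Lambda:=W_n(R)[u,t]/(ut-p),\qquad \deg u=1,\quad \deg t=-1 .
\]
For a graded $\Lambda$-module $M=\bigoplus M^a$, put $M^+:=M/(u-1)M$ and $M^-:=M/(t-1)M$. The images of $y\in M$ are denoted by $y^\pm$. A quasi-coherent sheaf on $T^{\Syn}\otimes\BZ/p^n\BZ$ is a graded $\Lambda$-module $M$ with a Frobenius-semilinear bijection $\varphi:M^+\to M^-$. The Breuil--Kisin twist is given by $M\{j\}^a=M^{a+j}$.

The morphism $\gamma:\Spec\Lambda\to\sS$ is affine and faithfully flat. We write $K_\Lambda$ for the graded complex $\gamma^*K$. A sheaf $N$ is \emph{coherent} if $N_\Lambda$ is finitely presented. Cohomology sheaves are denoted by $\cH^i$. All sheaves on $\sS$ are assumed quasi-coherent.

\subsection{The complexes $H(X)$}\label{ss:H}
Let $f:X\to S$ be a quasi-compact syntomic stack with affine diagonal, or a filtered limit of affine syntomic $S$-schemes. Put
\[
H(X):=Rf^{\Syn}_*\cO\in D(\sS),\qquad \Hdg(X):=\bigoplus_a R\Gamma(X,\textstyle\bigwedge^aL_{X/S})[-a].
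\]
Then $H(X)_\Lambda$ is the reduction modulo $p^n$ of the Rees complex of the Nygaard filtration on the crystalline cohomology of $X\times_ST$. Its tensor product with $R=\Lambda/(u,t)$ is $\Hdg(X)\otimes_AR$. If $X$ is smooth and projective then $H(X)$ is perfect.

Call $K\in D(\sS)$ \emph{effective} if $K_\Lambda\otimes_\Lambda\Lambda/(t)$ vanishes in negative graded degrees. The complexes $H(X)$ are effective. Effectivity is preserved by colimits, finite limits and tensor products.

\subsection{The Hodge test}
We say that a complex $K$ has \emph{amplitude $\ge m$} if $K\otimes\cF\in D^{\ge m}$ for every sheaf (or module) $\cF$.

\begin{lem}\label{l:test}
Let $K\in D(\sS)$ be effective. If $K_\Lambda\otimes_\Lambda R$ has amplitude $\ge m$ then so does $K$. In particular, if $K_\Lambda\otimes_\Lambda R=0$ then $K=0$.
\end{lem}

\begin{proof}
We show that $K_\Lambda\otimes M\in D^{\ge m}$ for every graded $\Lambda$-module $M$. We can assume that $pM=0$.

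Suppose that $tM=0$. Passing to filtered colimits, we can assume that the grading of $M$ is bounded below. The submodules $M^{\ge a}$ have successive quotients which are $R$-modules, and $K_\Lambda\otimes M^{\ge a}$ lives in graded degrees $\ge a$. This proves the claim for such $M$, and hence for every $t$-power torsion module.

In particular, $K_\Lambda^+\otimes_{W_n(R)}M_0\in D^{\ge m}$ for every $R$-module $M_0$. Using $\varphi$, we get the same for $K_\Lambda^-$. This proves the claim if $t$ is invertible on $M$. In general, use the kernel and cokernel of $M\to M[t^{-1}]$.
\end{proof}

So the K\"unneth formula for $H$ follows from that for $\Hdg$, and $H(X)$ has amplitude $\ge0$.

\subsubsection{Quotients by tori}\label{sss:tori}
Let a split torus $\TT$ with Lie algebra $\mathfrak t$ act on a smooth $S$-scheme $X$. Then $\Hdg([X/\TT])$ has a natural filtration, finite in each weight, whose graded pieces are
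\[
R\Gamma(X,\Omega^a_{X/S})^{\TT}\otimes\Sym^b(\mathfrak t^*)[-a-2b]
\]
(see \cite{To}). By Lemma~\ref{l:test}, the powers of the first Chern class give
\[
H([\BA^1/\BG_m])=H(B\BG_m)=\bigoplus_{a\ge0}\cO\{-a\}[-2a].
\]
Here $\BG_m$ may act on $\BA^1$ with any nonzero weight, and we omit base change to $S$ from the notation.

Write $B\mu_{p^n}=[\BG_m/\BG_m]$, where the action has weight $p^n$. The tautological $\mu_{p^n}$-torsor has a Kummer class in $H^1$ with coefficients in $\cO\{1\}$. Its Hodge realization is, up to sign, $\dlog$ of the coordinate. So by Lemma~\ref{l:test},
\begin{equation}\label{e:Bmu}
H(B\mu_{p^n})=H(B\BG_m)\oplus H(B\BG_m)\{-1\}[-1],
\end{equation}
where the first summand is embedded by pullback.

\section{Formulation of the main theorem}\label{s:main}
\subsection{The theorem}\label{ss:thm}

\begin{thm}\label{t:main}
Let $S$ be a smooth $k$-scheme and $N$ a coherent sheaf on $S^{\Syn}\otimes\BZ/p^n\BZ$. Zariski-locally on $S$, there exist a smooth projective morphism $Y\to S$, integers $i,j$, and morphisms
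\[
N\longrightarrow\cH^i(K)\longrightarrow N,\qquad K:=H(Y)\{j\},
\]
whose composition is the identity. Moreover, the second morphism is induced by a global section of $\cH^{-i}(K^\vee\otimes N)$.
\end{thm}

The proof will be given in \S\ref{s:proof}.

\subsubsection{Remarks}\label{sss:rem}
(i) The last sentence of the theorem makes the splitting stable under base change. For any morphism $x$ with target $\sS$, flat or not, $x^*N$ is a direct summand of $\cH^i(Lx^*K)$, functorially in $x$. Indeed, both the first morphism and the section can be pulled back.

(ii) The twist is needed because $H(Y)$ is effective. The assumption that $N$ is torsion is also needed: over $\BF_p$ there are $F$-gauges of rank $1$ whose Frobenius eigenvalue is transcendental.

\subsection{Consequences}\label{ss:cor}
\subsubsection{Katz data}
Let $S$ be smooth over $\BF_p$. By a \emph{Katz datum} we mean a vector bundle $V$ on $S$ with an integrable connection $\nabla$, together with:

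(a) a finite decreasing filtration by subbundles $\Fil^a$ satisfying Griffiths transversality;

(b) a finite increasing filtration by horizontal subbundles $\Fil_a$;

(c) horizontal isomorphisms $\Fr_S^*\gr^aV\simeq\gr_aV$.

\noindent We require that under (c), the map induced by the $p$-curvature on $\gr_\bullet V$ corresponds to minus the Kodaira--Spencer map. Katz data are the same as vector bundles on $S^{\Syn}\otimes\BF_p$; see \cite[App.~D]{Dr} (with $G=GL(d)$ and any cocharacter) and \cite[Ch.~2]{B}. We use this dictionary only in the next statement.

\begin{cor}[Converse to Katz's theorem]\label{c:Katz}
Let $V$ be a Katz datum. Zariski-locally on $S$, there are a smooth projective $f:Y\to S$ and integers $i,j$ such that $(V,\nabla)$ is a direct summand of $R^if_*\Omega^\bullet_{Y/S}$ with its Gauss--Manin connection. Compatibly with this, $\Fil^aV$, $\Fil_aV$ and $\gr^aV$ are direct summands of
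\[
R^if_*\Omega^{\ge a+j}_{Y/S},\qquad R^if_*\tau_{\le a+j}\Omega^\bullet_{Y/S},\qquad R^{i-a-j}f_*\Omega^{a+j}_{Y/S},
\]
and the isomorphisms (c) are induced by the Cartier isomorphism.
\end{cor}

\begin{proof}
Apply \S\ref{sss:rem}(i) to the Hodge-filtered de Rham stack of $S$, to the conjugate-filtered one, and to the Hodge stack.
\end{proof}

\subsubsection{The stacks $\BT_n^G$}
An object $\cE\in\BT_n^G(S)$ in the sense of \cite[App.~C]{Dr} gives a $(\BG_m\ltimes G)$-torsor on $\sS$. So a representation $V$ of $\BG_m\ltimes G$ on a finite free $\BZ/p^n\BZ$-module gives a vector bundle $V_\cE$ on $\sS$. Theorem~\ref{t:main} applies to it.

\begin{cor}\label{c:BT}
For all $G$, $n$, $\cE$ and $V$, a twist of $V_\cE$ is Zariski-locally on $S$ a direct summand of $\cH^i(H(Y))$ for some smooth projective $Y\to S$ and some $i$. \qed
\end{cor}

The same holds for the stacks $\BT_n^{G,\mu}$ of \cite{GM}. For large $p$, the integral models of Shimura varieties of types $E_6$ and $E_7$ map to these stacks \cite{MY}. So on their special fibers, the canonical $F$-gauges modulo $p^n$ are locally direct summands of the cohomology of smooth projective families.

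\subsection{A convenient notion}
For $K\in D(\sS)$ and a sheaf $\cF$, put
\[
h_K(\cF):=\Gamma(\sS,\cH^0(K\otimes\cF)).
\]
We say that $N$ \emph{occurs in} $K$ if the functor $\Hom(N,-)$ is a retract of $h_K$. Most of the article is devoted to showing that $N$ occurs in a shift of a twist of some $H(Y)$.

\begin{lem}\label{l:occurs}
Suppose that $N$ occurs in $K$.

(i) If $K$ is a retract of $K'$, or if there is a morphism $K\to K'$ whose cone has amplitude $\ge1$, then $N$ occurs in $K'$.

(ii) If $K$ is a filtered colimit of complexes $K_\alpha$, then $N$ occurs in some $K_\alpha$.

(iii) $N$ still occurs in $K$ after restricting to an affine open subset of $S$.
\end{lem}

\begin{proof}
Statement (i) is clear. For (ii), note that $h_K=\varinjlim h_{K_\alpha}$, so by Yoneda's lemma the morphism $\Hom(N,-)\to h_K$ lifts to some $h_{K_\alpha}$. For (iii), evaluate on direct images from the open subset.
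\end{proof}

\subsubsection{Extending $k$}\label{sss:ext}
Call a finite extension $k_1/k$ \emph{harmless} if its degree is prime to $p$. Let $\pi:\sS_1\to\sS$ be the corresponding finite \'etale morphism. If $\pi^*N$ occurs in $K$ then $N$ occurs in $\pi_*K$, by the trace. The extensions $k\BF_{p^f}/k$ with $p\nmid f$ are harmless, and their union is an infinite field.

\section{Presenting an $F$-gauge by infinitesimal schemes}\label{s:pres}
\subsection{The schemes $X_m$}
\subsubsection{Definition}
Put
\[
X_m:=\Spec R[w_1^{1/p^\infty},\dots,w_m^{1/p^\infty}]/(w_1,\dots,w_m).
\]
This is the limit of the finite flat $S$-schemes
\[
X_{m,r}:=\Spec A[x_1^{1/p^r},\dots,x_d^{1/p^r},w_1^{1/p^r},\dots,w_m^{1/p^r}]/(w_1,\dots,w_m),
\]
and $H(X_m)=\varinjlim_r H(X_{m,r})$. Using the functions $x_j\otimes1-1\otimes x_j$, we identify
\begin{equation}\label{e:product}
X_m\times_ST=X_{d+m}
\end{equation}
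as schemes over the second factor $T$.

\subsubsection{The monomial basis}
Let $E_m:=(\BZ[1/p]_{\ge0})^m$. For $b\in E_m$ put
\[
|b|:=\sum_j\lfloor b_j\rfloor,\qquad e_b:=\prod_j [w_j]^{b_j}/\lfloor b_j\rfloor!\ \in A_{\rm crys}(X_m).
\]
The $e_b$ form a topological basis of $A_{\rm crys}(X_m)$ over $W(R)$. By Legendre's formula, Frobenius takes $e_b$ to $p^{|b|}c_be_{pb}$, where $c_b\in\BZ_p^\times$. So the Rees algebra of the Nygaard filtration is, modulo $p^n$, the free $\Lambda$-module with basis $e_b$, where $\deg e_b=|b|$. Its gluing is given by $\varphi(e_b^+)=c_be_{pb}^-$.

In view of \eqref{e:product}, $H(X_m)$ is a flat sheaf, and $H(X_m)_\Lambda$ has the basis $e_\beta$, $\beta\in E_{d+m}$.

\subsubsection{Sections}
For a sheaf $\cF$ on $\sS$, let $\cF(X_m):=h_{H(X_m)}(\cF)$. This is the group of sections of $\cF$ over $X_m^{\Syn}\otimes\BZ/p^n\BZ$. Since $X_m$ is a $T$-scheme, such a section is a finite sum $\sum_{b\in E_m} y_be_b$ with
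\begin{equation}\label{e:section}
y_b\in\cF_\Lambda^{-|b|},\qquad y_{pb}^-=c_b\,\varphi(y_b^+)\quad\text{for all }b.
\end{equation}
We can also pull back $s\in\cF(X_m)$ to \eqref{e:product}. The resulting sum $\sum_{\beta\in E_{d+m}}s_\beta e_\beta$ will be called the \emph{full expansion} of $s$. It is the image of $s$ in $(H(X_m)\otimes\cF)_\Lambda$, and $s_{(0,b)}=y_b$.

\subsection{Generators}
\subsubsection{Normalizing $N$}\label{sss:norm}
Let $N$ be coherent. Write $N^a$ for $N_\Lambda^a$. By finite presentation, $u:N^a\to N^{a+1}$ is bijective for $a\gg0$, and $t:N^a\to N^{a-1}$ is bijective for $a\ll0$. We call $N$ \emph{normalized} if the first statement holds for all $a\ge-n$. This can be achieved by twisting.

In the rest of this section $N$ is normalized. Fix $C_0\ge1$ such that the second statement holds for $a\le n-C_0$. Then $N^a\simeq N^+$ for $a\ge-n$, and $N^a\simeq N^-$ for $a\le n-C_0$.

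For $i\ge0$ and $C\ge C_0$ put
\[
b(i,C):=(\underbrace{1,\dots,1}_i,\underbrace{1/p,\dots,1/p}_C)\in E_{i+C}.
\]
If $b=b(i,C)$ then $|b|=i$, while $|p^{-a}b|=0$ and $|p^ab|\ge C_0$ for $a\ge1$.

\begin{lem}\label{l:string}
Let $b=b(i,C)$ and $y\in N^{-i}$. There is a unique element of $N(X_{i+C})$ which is supported on $p^{\BZ}b$ and has $y_b=y$.
\end{lem}

\begin{proof}
By the bijections from \S\ref{sss:norm}, equation \eqref{e:section} determines all the coefficients $y_{p^ab}$ in terms of $y_b$. It remains to see that almost all of them vanish. The element $y_{pb}$ is divisible by $t^n$, and $t$ acts on $N^+$ as $p$. So $y_{pb}^+=0$, and $y_{p^ab}=0$ for $a\ge2$. Similarly, $y_{b/p}\in N^0$ is divisible by $u^n$. So $y_{b/p}^-=0$, and $y_{p^ab}=0$ for $a\le-2$.
\end{proof}

\subsubsection{The section $\nu$}\label{sss:nu}
The module $N_\Lambda$ has finitely many homogeneous generators of degrees $\le0$. Apply Lemma~\ref{l:string} to each of them, using disjoint sets of variables, and add the results. We get an integer $m$ and a section
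\[
\nu\in N(X_m)
\]
whose full expansion has the following properties: $\nu_0=0$, and the $\nu_\beta$ generate $N_\Lambda$.

\subsection{Relations}
By a \emph{formal sum} we mean a finite $\BZ$-linear combination of morphisms of schemes. It acts on cohomology by the same combination of pullbacks. The next two lemmas show that every linear relation between the $\nu_\beta$ can be expressed by a formal sum.

\begin{lem}\label{l:interp}
Let $\beta\in E_g\setminus\{0\}$ and $i\ge0$. Let $C$ be large enough, and put $b=b(i,C)$. For every $\lambda\in\Lambda^{|\beta|-i}$ there is a formal sum $\Psi$ of $T$-morphisms $X_{i+C}\to X_g$ such that the coefficient of $e_b$ in $\Psi^*e_{\beta'}$ equals $\lambda$ if $\beta'=\beta$, and equals $0$ otherwise.
\end{lem}

\begin{proof}
Put $i':=\min(i,|\beta|)$. Write $i'=\sum i_j$ with $0\le i_j\le\lfloor\beta_j\rfloor$. For $c\in\BZ[1/p]_{\ge0}$ let $s(c)$ be the sum of its digits in base $p$. We write each $\beta_j$ as a sum of \emph{parts}, $\beta_j=\sum_{l\in J_j}\epsilon_l$, where the index sets $J_j$ are disjoint. The parts are:
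\begin{itemize}
\item $i_j$ parts equal to $1$;
\item $p(\lfloor\beta_j\rfloor-i_j)$ parts equal to $1/p$;
\item $s(\beta_j-\lfloor\beta_j\rfloor)$ negative powers of $p$, given by the expansion of the fractional part.
\end{itemize}
Let $C$ be at least the total number of parts smaller than $1$.

To each part equal to $1$ assign one of the first $i$ variables $w$. To each other part assign one of the last $C$ variables. Different parts get different variables. Assign all unused variables to one chosen part $l_0$; there is such a part because $\beta\ne0$. This gives a factorization $w^b=\prod_l\mu_l$ into nonconstant monomials in disjoint sets of variables.

For $a\in R$ put $z_{l_0}:=(a\mu_{l_0})^{1/\epsilon_{l_0}}$, and put $z_l:=\mu_l^{1/\epsilon_l}$ for $l\ne l_0$. Each $z_l$ lies in the ideal $(w_1,\dots,w_{i+C})$ of the perfect ring $R[w^{1/p^\infty}]$. So there is a $T$-morphism $\psi_a:X_{i+C}\to X_g$ which takes the $p^r$-th root of the $j$-th coordinate to $(\sum_{l\in J_j}z_l)^{1/p^r}$. We have
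\[
\psi_a^*e_{\beta'}=\prod_j\frac{1}{\lfloor\beta'_j\rfloor!}\Big[\sum_{l\in J_j}z_l\Big]^{\beta'_j},\qquad
\Big[\sum_l z_l\Big]^c=\lim_{r\to\infty}\Big(\sum_l[z_l]^{1/p^r}\Big)^{cp^r}.
\]
The only monomial in the $[z_l]$ which contributes to $e_b=[w]^b$ is $\prod[z_l]^{\epsilon_l}=[a]e_b$. By homogeneity, it appears only if $\beta'=\beta$.

For $\beta'=\beta$, its coefficient in the $j$-th Teichm\"uller factor is a limit of multinomial coefficients. By Legendre's formula, they all have valuation $(\#J_j-s(\beta_j))/(p-1)$. The valuation of $\lfloor\beta_j\rfloor!$ is $(\lfloor\beta_j\rfloor-s(\lfloor\beta_j\rfloor))/(p-1)$. The difference of these two numbers is $\lfloor\beta_j\rfloor-i_j$. So in $A_{\rm crys}$ the coefficient of $e_b$ in $\psi_a^*e_\beta$ is $v\,p^{|\beta|-i'}[a]$, where $v\in\BZ_p^\times$ does not depend on $a$.

In the Rees algebra this coefficient becomes $v[a]u^{|\beta|-i}$ if $|\beta|\ge i$, and $v[a]t^{i-|\beta|}$ otherwise. Since $R$ is perfect, these elements generate the abelian group $\Lambda^{|\beta|-i}$ as $a$ varies.
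\end{proof}

\begin{lem}\label{l:proj}
Let $b=b(i,C)$, and let $E\subset E_{i+C}$ be finite. If $f$ is large enough and $\BF_{p^f}\subset k$, then there is a formal sum $\Pi$ of $T$-automorphisms of $X_{i+C}$ such that for $c\in E$ one has $\Pi^*e_c=e_c$ if $c\in p^\BZ b$, and $\Pi^*e_c=0$ otherwise.
\end{lem}

\begin{proof}
The group $\Theta:=(\BF_{p^f}^\times)^{i+C}$ acts by scaling the variables, and $\theta^*e_c=[\theta]^ce_c$. Let $\Pi$ be congruent modulo $p^n$ to
\[
\frac1{\#\Theta}\sum_{\theta}\Tr_{W(\BF_{p^f})/\BZ_p}([\theta]^{-b})\cdot\theta\ \in\ \BZ_p[\Theta].
\]
Then $\Pi^*$ multiplies $e_c$ by the number of $a\in\BZ/f\BZ$ such that $c\equiv p^ab$ modulo $p^f-1$. For $c\in p^\BZ b$ and $f\ge2$ this number is $1$.

Suppose that it is nonzero. Multiplying $c$ by a power of $p$, we can assume that the $c_j$ are integers smaller than $p^{f_0}$, where $f_0$ depends only on $E$. Let $f>f_0+1$. The congruence forces each $c_j$ to be a power of $p$, so $c_j=p^{a_j}b_j$ with $0\le a_j\le f_0$. It also gives $a_j\equiv a$ modulo $f$. So all $a_j$ are equal, and $c\in p^\BZ b$.
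\end{proof}

\begin{prop}\label{p:pres}
Let $\nu$ be as in \S\ref{sss:nu}. Let $\fB\subset E_{d+m}$ be a finite set containing the support of its full expansion. After a harmless extension of $k$, there are finitely many formal sums $\Phi_\alpha$ of $S$-morphisms $X_{m_\alpha}\to X_m$ with the following properties.

(i) $\Phi_\alpha^*\nu=0$ for all $\alpha$.

(ii) Let $\cF$ be a sheaf and $s\in\cF(X_m)$. Suppose that the full expansion of $s$ is supported on $\fB$ and that $\Phi_\alpha^*s=0$ for all $\alpha$. Then $s$ is the image of $\nu$ under a unique morphism $N\to\cF$.
\end{prop}

\begin{proof}
By \eqref{e:product}, an $S$-morphism $X_{m'}\to X_m$ is the same as a $T$-morphism $X_{m'}\to X_{d+m}$. The pullback of a section is computed by applying the latter to its full expansion.

Let $\Phi_0$ be the zero section $T\to X_m$. Then $\Phi_0^*s=s_0$, so $\Phi_0^*\nu=0$.

Consider the graded module of relations between the generators $\nu_\beta$, $\beta\in\fB\setminus\{0\}$. It is finitely generated. Multiplication by $u$ is bijective on it in degrees $\ge0$, because this holds for $N_\Lambda$ and for the free module on these generators. So it is generated by finitely many relations of the form
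\[
\sum_\beta\lambda_\beta\nu_\beta=0,\qquad\lambda_\beta\in\Lambda^{|\beta|-i},\quad i\ge0.
\]

Fix one of them, and let $b=b(i,C)$ with $C$ large. Add the formal sums given by Lemma~\ref{l:interp} for the elements $\lambda_\beta$. The pullbacks of the $e_\beta$, $\beta\in\fB$, involve only finitely many monomials. So after a harmless extension of $k$ we can compose with the projector from Lemma~\ref{l:proj}. We get a formal sum $\Phi$ such that for every $s$ whose full expansion is supported on $\fB$, the section $\Phi^*s$ is supported on $p^\BZ b$ and has coefficient $\sum\lambda_\beta s_\beta$ at $b$. By the uniqueness in Lemma~\ref{l:string}, $\Phi^*\nu=0$.

These formal sums and $\Phi_0$ satisfy (i). If $s$ is as in (ii), then $s_0=0$ and the $s_\beta$ satisfy all the relations. So there is a $\Lambda$-linear map $N_\Lambda\to\cF_\Lambda$ taking $\nu_\beta$ to $s_\beta$. Evaluation at $\nu$ embeds the sheaf $\cH om(N,\cF)$ into $H(X_m)\otimes\cF$. We have shown that $s$ lies in this subsheaf after pullback by the faithfully flat morphism $\gamma$. This proves (ii).
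\end{proof}

\section{From infinitesimal schemes to smooth projective ones}\label{s:EM}
\subsection{Geometric complexes}
\subsubsection{The category $\cC$}
Let $\cC_0$ be the $\infty$-category of compact presheaves of spectra on the category of smooth projective $S$-schemes. The functor $H$ extends to an exact functor on $\cC_0^{\rm op}$, and then to a colimit-preserving functor
\[
\rho:\cC\to D(\sS),\qquad\cC:=\operatorname{Ind}(\cC_0^{\rm op}).
\]
The complexes $\rho(c)$ with $c\in\cC_0$ will be called \emph{geometric}. They are perfect.

The functor $\rho$ factors through the Verdier quotient $\overline{\cC}:=\cC/\Ker\rho$. For every $c\in\overline\cC$, the complex $\rho(c)$ is a filtered colimit of geometric ones.

\begin{prop}\label{p:geom}
A normalized coherent sheaf occurs in a geometric complex after a harmless extension of $k$.
\end{prop}

The proof will be given in \S\ref{ss:proofgeom}. The problem is to lift to $\overline\cC$ the complexes $H(X_{m,r})$ and the pullback maps between them.

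\subsection{The Eilenberg--Moore construction}
\subsubsection{Presentations}
A \emph{presentation} of an $S$-scheme $X$ consists of a finite syntomic morphism $\pi:Y\to B$ of smooth projective $S$-schemes, a section $s:S\to B$, and an isomorphism $X\simeq Y\times_BS$. We require that all the complexes $\pi_*\bigwedge^aL_{Y/B}$ belong to the thick subcategory generated by $\cO_B$.

The cobar construction $Y\times_SB^\bullet$ is a cosimplicial smooth projective $S$-scheme with a coaugmentation from $X$. It defines a simplicial object of $\cC$. Let $\widehat X\in\cC$ be its colimit. The object $\widehat X$ and the map
\begin{equation}\label{e:EM}
\rho(\widehat X)=H(Y)\otimes_{H(B)}\cO\longrightarrow H(X)
\end{equation}
are functorial in the presentation.

\begin{lem}\label{l:EM}
The map \eqref{e:EM} is an isomorphism.
\end{lem}

\begin{proof}
By Lemma~\ref{l:test}, we can replace $H$ by $\Hdg$. For a perfect complex $P$ on $B$, put $\Hdg(B,P):=\bigoplus_aR\Gamma(B,P\otimes\Omega^a_{B/S})[-a]$. The $\Hdg(B)$-module $\Hdg(Y)$ has a filtration, finite in each weight, with graded pieces $\Hdg(B,\pi_*\bigwedge^aL_{Y/B})[-a]$. So it suffices to show that
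\[
\Hdg(B,P)\otimes_{\Hdg(B)}A\longrightarrow Ls^*P
\]
is an isomorphism for $P=\pi_*\bigwedge^aL_{Y/B}$. This holds for $P=\cO_B$, and hence on the thick subcategory generated by $\cO_B$.
\end{proof}

\subsection{A supply of presentations}
Let $B$ be a smooth projective $S$-scheme with a section $s$. Call a vector bundle on $B$ \emph{unipotent} if it is an iterated extension of pullbacks of vector bundles on $S$. As $S$ is affine, such a bundle lies in the thick subcategory generated by $\cO_B$.

\subsubsection{The schemes $U(\cE)$}\label{sss:U}
Let $\cE$ be a vector bundle on $B$ with a subbundle $\cO_B\subset\cE$ and a $p$-linear endomorphism $\phi$ such that $\phi(1)=1$. Assume that $\cM:=\cE/\cO_B$ is unipotent and that $\phi$ is nilpotent on $\cM$.

Let $U(\cE)$ be the $B$-scheme of linear functionals $\ell$ on $\cE$ such that $\ell(1)=1$ and $\ell(\phi e)=\ell(e)^p$. It depends contravariantly on $\cE$. It is a torsor under the finite flat group scheme
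\[
G:=\Ker(\Fr-\phi^*:V\to V^{(p)}),\qquad V:=\Spec\Sym\cM .
\]

\begin{lem}\label{l:embed}
$G$ embeds into a projective abelian scheme over $B$.
\end{lem}

\begin{proof}
We have $G\subset V[\Fr^r]$ for some $r$. Using an ample line bundle on $B$, write $V=V_1/V_2$, where $V_2\subset V_1\subset V_0$ are subbundles of a trivial bundle $V_0$. The group $V_0[\Fr^r]$ is a power of $\alpha_{p^r}$, so it embeds into the base change $\cA_0$ of an abelian variety over $k$ by \cite[Thm.~3.1.1]{BBM}. Then $V[\Fr^r]\subset\cA_0/V_2[\Fr^r]$.
\end{proof}

\begin{lem}\label{l:supply}
Let $G\subset\cA$ be any such embedding. The morphism
\[
\pi:U(\cE)\times^G\cA\to\cA/G,
\]
with the section $S\overset s\to B\overset0\to\cA/G$, is a presentation of $U(s^*\cE)$.
\end{lem}

\begin{proof}
The source is an $\cA$-torsor over $B$, and it is finite over $\cA/G$. So both schemes are smooth and projective over $S$. The morphism $\pi$ is a $G$-torsor with the required fiber.

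Filter the algebra of functions on $G$ by degree. Translations act trivially on the associated graded algebra, which is the quotient of $\Sym\cM$ by the $p$-th powers of the sections of $\cM$. This quotient is unipotent, so $\pi_*\cO$ and $\pi_*\cO/\cO$ are unipotent.

The cotangent complex of $\pi$ is the pullback of $[\Fr^*\cM\to\cM]$. So its exterior powers are finite extensions of shifts of pullbacks of unipotent bundles. It remains to use the projection formula.
\end{proof}

We denote this presentation by $P(\cE,\cA)$.

\subsubsection{The objects $\widehat X_{m,r}$}
Take $B=S$. Let $\cE$ be the $A$-module spanned by $1$ and the functions $x_j^{1/p^a}$, $w_j^{1/p^a}$ for $1\le a\le r$, and let $\phi$ be the $p$-th power map. Then $U(\cE)=X_{m,r}$. We choose $\cA$ and get an object $\widehat X_{m,r}\in\cC$ with $\rho(\widehat X_{m,r})=H(X_{m,r})$.

The morphisms constructed in \S\ref{s:pres} do not respect the torsor structures. Nevertheless, they lift.

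\begin{lem}\label{l:lift}
For every $S$-morphism $\psi:X_{m',r'}\to X_{m,r}$, the pullback $\psi^*$ is the image under $\rho$ of a morphism $\widehat X_{m,r}\to\widehat X_{m',r'}$ in $\overline\cC$.
\end{lem}

\begin{proof}
Write $\psi:X'\to X$. Let $P=P(\cE,\cA)$ and $P'=(\pi':Y'\to B',s')$ be the chosen presentations of $X$ and $X'$.

Put $\cE':=\pi'_*\cO_{Y'}$, with the $p$-th power map. It satisfies the assumptions of \S\ref{sss:U} over $B'$. Indeed, unipotence was shown in the proof of Lemma~\ref{l:supply}, and nilpotence holds because $\pi'$ is a torsor under an infinitesimal group. Let $G'$ be the corresponding group, and choose an embedding $G'\subset\cA'$. Then $P_1:=P(\cE',\cA')$ is a presentation of $X'':=U(s'^*\cE')$.

Evaluation of functions gives $Y'\to U(\cE')$. Together with the zero section of $\cA'$, it defines a morphism of presentations $P'\to P_1$.

We have $s'^*\cE'=\cO(X')$. So $\psi$ gives a map $\cE\to s'^*\cE'$, and hence a morphism of torsors $X''\to X$ over a homomorphism $s'^*G'\to G$. The composition $X'\to X''\to X$ equals $\psi$. Embed $s'^*G'$ diagonally into $s'^*\cA'\times\cA$, and let $P_2$ be the resulting presentation of $X''$. We get morphisms of presentations
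\[
P'\longrightarrow P_1\longleftarrow P_2\longrightarrow P
\]
which induce $X'\to X''=X''\to X$. By Lemma~\ref{l:EM}, the middle arrow gives an isomorphism in $\overline\cC$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:geom}}\label{ss:proofgeom}
Let $\nu\in N(X_m)$ be as in \S\ref{sss:nu}. Since $h_K$ commutes with filtered colimits in $K$, there are an integer $r$, an object $c\in\cC_0$ and a morphism $c\to\widehat X_{m,r}$ in $\cC$ such that $\nu$ lifts to some $\tilde\nu\in h_{\rho(c)}(N)$.

The complex $\rho(c)_\Lambda$ is perfect. So its map to $H(X_m)_\Lambda$ factors through $\bigoplus_{\beta\in\fB}\Lambda e_\beta$ for a finite set $\fB$. Thus for every $\cF$, the image of $h_{\rho(c)}(\cF)\to\cF(X_m)$ consists of sections whose full expansion is supported on $\fB$.

Apply Proposition~\ref{p:pres} to $\fB$, extending $k$ as required there. For large $r'$ the $\Phi_\alpha$ induce formal sums of morphisms $X_{m_\alpha,r'}\to X_{m,r}$. Increasing $r'$, we can assume that they kill the image of $\tilde\nu$. By Lemma~\ref{l:lift}, the map
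\[
\rho(c)\longrightarrow\bigoplus_\alpha H(X_{m_\alpha,r'})
\]
lifts to $\overline\cC$. So its fiber $K$ is a filtered colimit of geometric complexes.

The target of this map has amplitude $\ge0$. Therefore
\[
h_K=\Ker\Big(h_{\rho(c)}\to\bigoplus_\alpha h_{H(X_{m_\alpha,r'})}\Big).
\]
In particular $\tilde\nu\in h_K(N)$, which gives a morphism $\Hom(N,-)\to h_K$. By Proposition~\ref{p:pres}(ii), the map $h_K(\cF)\to\cF(X_m)$ lands in the subgroup $\Hom(N,\cF)$. It takes $\tilde\nu$ to the identity of $N$. So $N$ occurs in $K$, and we conclude by Lemma~\ref{l:occurs}(ii). \qed

\section{From a diagram to a single stack}\label{s:pure}
\subsection{Plan of this section}
By a \emph{torus quotient} we mean a stack $[D/\TT]$, where $\TT$ is a split torus and $D$ is a smooth $S$-scheme of pure relative dimension with a $\TT$-action. We require $D$ to have a $\TT$-invariant affine morphism to a projective $S$-scheme $Z$ such that $\cO_D^\TT=\cO_Z$.

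\begin{prop}\label{p:stack}
If $N$ occurs in a geometric complex, then it occurs in $H(\sY)\{j\}[l]$ for some torus quotient $\sY$ and some integers $j,l$.
\end{prop}

In \S\ref{ss:arr} we replace the geometric complex by the cohomology of an arrangement of subschemes. In \S\ref{ss:def} we deform to the normal cone of the arrangement.

A \emph{cube} $Y_\bullet$ is a family of stacks $Y_\sigma$ indexed by the subsets of a finite set $I$, with compatible morphisms $Y_\tau\to Y_\sigma$ for $\sigma\subset\tau$. We write $\tfib H(Y_\bullet)$ for the fiber of $H(Y_\emptyset)\to\varprojlim_{\sigma\ne\emptyset}H(Y_\sigma)$.

\subsection{Reduction to an arrangement}\label{ss:arr}
\subsubsection{Reduction to a cube}
A compact presheaf of spectra is a retract of a shift of $\Sigma^\infty_+$ of a finite colimit of representable presheaves of spaces (see \cite[Prop.~1.4.3.7]{HA}). A finite colimit can be rewritten as a colimit over a finite poset \cite[\S4.2.3]{HTT}. So $N$ occurs in a shift of $K:=\varprojlim H(Y_i)$, where $i\mapsto Y_i$ is a functor from a finite poset $I$ to smooth projective $S$-schemes.

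Add to $I$ an element incomparable with the others, and assign to it the scheme $S$. Define a cube as follows: $Y_\emptyset:=S$; if $\sigma$ is a nonempty chain then $Y_\sigma:=Y_{\min\sigma}$; otherwise $Y_\sigma:=\emptyset$. For each $i$ the poset of nonempty chains in $I_{\ge i}$ is contractible. So $\varprojlim_{\sigma\ne\emptyset}H(Y_\sigma)=K\oplus\cO$, and $\tfib H(Y_\bullet)=K[-1]$. Thus $N$ occurs in a shift of $\tfib H(Y_\bullet)$.

\subsubsection{Making the morphisms closed immersions}
Choose a very ample line bundle $\cL_i$ on each $Y_i$. For $a\ge0$, the pullbacks of the bundles $\cL_i^{p^a}$, $i\ge j$, give a morphism $Y_j\to\prod_{i\ge j}B\BG_m$. Put
\[
\sP_j^{(a)}:=Y_j\times_{\prod_{i\ge j}B\BG_m}\prod_{i\in I}B\BG_m\ \simeq\ Y_j\times\prod_{i\not\ge j}B\BG_m .
\]
This is functorial in $j$. We get a cube $\sP^{(a)}_\bullet$ over $Y_\bullet$ as before, with $\sP^{(a)}_\emptyset:=\prod_{i\in I}B\BG_m$. Raising line bundles to the $p$-th power gives morphisms $\sP^{(a)}_\bullet\to\sP^{(a+1)}_\bullet$ over $Y_\bullet$.

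\begin{lem}
For large $a$, the map $\tfib H(Y_\bullet)\to\tfib H(\sP^{(a)}_\bullet)$ has a left inverse.
\end{lem}

\begin{proof}
Let $K_a$ be its cone. It has a filtration of length $\#I+1$, whose graded pieces are sums of shifted cones of the maps $H(Y_\sigma)\to H(\sP_\sigma^{(a)})$. By \S\ref{sss:tori}, the map $K_{a+n}\to K_a$ is zero on the graded pieces. So $K_a\to K_0$ is zero for $a\ge n(\#I+1)$. The boundary map $K_a\to\tfib H(Y_\bullet)[1]$ factors through $K_0$, so it vanishes.
\end{proof}

Fix such an $a$. Embed $Y_i$ into $P_i:=\BP^e_S$ using $\cL_i^{p^a}$, where $e$ is large. Put $P:=\prod_iP_i$ (product over $S$) and
\[
Y'_j:=Y_j\times_{\prod_{i\ge j}P_i}P\ \simeq\ Y_j\times\prod_{i\not\ge j}\BP^e .
\]
These are smooth closed subschemes of $P$, and $Y'_j\subset Y'_{j'}$ for $j\le j'$. We get a cube $Y'_\bullet$ with $Y'_\emptyset=P$, and a morphism $Y'_\bullet\to\sP_\bullet^{(a)}$. The cones of the maps $H(\sP^{(a)}_\sigma)\to H(Y'_\sigma)$ have amplitude $\ge 2e+1$. So for large $e$, $N$ occurs in a shift of $\tfib H(Y'_\bullet)$.

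\subsubsection{Separating incomparable subschemes}
Start with $(\BP^1_{\BF_p})^I$ and the divisors where one coordinate vanishes. For each incomparable pair $\{i,j\}$ in turn, blow up the intersection of the strict transforms of the $i$-th and $j$-th divisors. We get a smooth projective toric variety $\Xi$ with toric divisors $\Xi_i$. The intersection $\Xi_\sigma:=\bigcap_{i\in\sigma}\Xi_i$ is nonempty if and only if $\sigma$ is a chain. Put
\[
Z:=P\times\Xi,\qquad Z_i:=Y'_i\times\Xi_i,\qquad Z_\sigma:=\bigcap_{i\in\sigma}Z_i=Y'_\sigma\times\Xi_\sigma .
\]

The Frobenius of $\Xi$ acts on the cube $Z_\bullet$ over $Y'_\bullet$. It kills differential forms of positive degree on $\Xi_\sigma$, and $R\Gamma(\Xi_\sigma,\cO)=\BF_p$ if $\Xi_\sigma\neq\emptyset$. By Lemma~\ref{l:test}, the colimit of $H(Z_\bullet)$ along this action is $H(Y'_\bullet)$. So $H(Y'_\bullet)$ is a retract of $H(Z_\bullet)$, and
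\begin{equation}\label{e:arr}
N\text{ occurs in a shift of }\tfib H(Z_\bullet).
\end{equation}

The indices $i$ for which $Z_i$ contains a given point of $Z$ form a chain, so the corresponding $Y'_i$ form a flag. Hence $Z$ is covered by open sets with \'etale coordinates $z_a$ over $S$, in which each $Z_i$ is either empty or defined by some of the coordinates.

\subsection{Deformation to the normal cone}\label{ss:def}
\subsubsection{The stack $\sY$}
Let $\cI_i$ be the ideal of $Z_i$, and put $\cI_i^\kappa:=\cO_Z$ for $\kappa\le0$. Define
\[
D:=\Spec_Z\bigoplus_{\kappa\in\BZ^I}\Big(\bigcap_i\cI_i^{\kappa_i}\Big)q^{-\kappa},
\]
where $q=(q_i)_{i\in I}$ are new variables. In the local coordinates above, put $y_a:=z_a/\prod q_i$, the product being over the nonempty $Z_i$ on which $z_a$ vanishes. Looking at monomials, we see that the $y_a$ and $q_i$ are \'etale coordinates on $D$; if $Z_i$ is empty in the chart then $q_i$ is invertible. So $D$ is smooth over $S$.

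The grading defines an action of $\TT:=\BG_m^I$ on $D$. We compose this action with the $p^n$-th power map of $\TT$, and let $\sY:=[D/\TT]$ be the quotient for the new action. It is a torus quotient.

For $\tau\subset\sigma\subset I$ put
\[
D_{\sigma,\tau}:=Z_\sigma\times\BA^\tau\times\BG_m^{I\setminus\tau},\qquad\sY_{\sigma,\tau}:=[D_{\sigma,\tau}/\TT].
\]
Restriction of functions to $Z_\sigma$ defines an equivariant morphism $D_{\sigma,\tau}\to D$. These morphisms are compatible with the inclusions $D_{\sigma',\tau'}\subset D_{\sigma,\tau}$ for $\sigma'\supset\sigma$, $\tau'\subset\tau$. The poset of pairs $(\sigma,\tau)$ is a product over $i\in I$ of three-element posets. On cohomology, the $i$-th factor has the shape
\[
(i\notin\sigma)\longrightarrow(i\in\sigma\setminus\tau)\longleftarrow(i\in\tau).
\]

\begin{lem}\label{l:def}
The map $H(\sY)\to\varprojlim H(\sY_{\sigma,\tau})$ is an isomorphism.
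\end{lem}

\begin{proof}
By Lemma~\ref{l:test} and \S\ref{sss:tori}, it suffices to prove the same statement for the $\cO_Z$-modules of $\TT$-invariant relative differential forms. By \'etale base change, we can assume that $Z$ is an affine space over $S$ with coordinates $z_a$, and that each $Z_i$ is empty or a coordinate subspace. Then everything is graded by monomials $z^m$.

Fix $m$. Let $\Omega_m:=z^m\bigwedge(\dlog z_a:m_a>0)$ be the corresponding part of $\Omega^*_{Z/S}$. Let $I_m$ be the set of $i$ such that $z^m$ vanishes on $Z_i$. In the coordinates $y_a,q_i$ we see that the invariant forms of multidegree $m$ on $D$ are
\[
\Omega_m\otimes\textstyle\bigwedge(\dlog q_i:i\in I_m).
\]
On $D_{\sigma,\tau}$ they are $0$ if $\sigma\cap I_m\ne\emptyset$, and $\Omega_m\otimes\bigwedge(\dlog q_i:i\notin\tau)$ otherwise.

So the diagram is the tensor product of $\Omega_m$ and of one diagram for each $i\in I$. Put $A_i:=A\oplus A\dlog q_i$. For $i\in I_m$ this diagram is $A_i\to0\leftarrow0$, with limit $A_i$. For $i\notin I_m$ it is $A_i\overset{=}\to A_i\leftarrow A$, with limit $A$. This agrees with the description of the forms on $D$.
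\end{proof}

\subsubsection{Proof of Proposition~\ref{p:stack}}
By the K\"unneth formula,
\[
H(\sY_{\sigma,\tau})=H(Z_\sigma)\otimes\bigotimes_{i\in\tau}H(B\BG_m)\otimes\bigotimes_{i\notin\tau}H(B\mu_{p^n}).
\]
By \eqref{e:Bmu}, the arrow $H(B\BG_m)\to H(B\mu_{p^n})$ has the arrow $0\to\cO\{-1\}[-1]$ as a direct summand. So the diagram $H(\sY_{\sigma,\tau})$ has a direct summand which equals $H(Z_\sigma)\{-\#I\}[-\#I]$ for $\tau=\emptyset$ and vanishes for $\tau\ne\emptyset$. Its limit is $\tfib H(Z_\bullet)\{-\#I\}[-\#I]$. By Lemma~\ref{l:def}, this is a direct summand of $H(\sY)$. It remains to use \eqref{e:arr}. \qed

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}
\subsection{Constructing $Y$}
It suffices to work near a closed point $s\in S$. Shrinking $S$ and twisting $N$, we can assume that $S$ is as in \S\ref{s:rec} and that $N$ is normalized.

By Propositions~\ref{p:geom} and \ref{p:stack}, after a harmless extension of $k$ the sheaf $N$ occurs in $H(\sY)\{j\}[l]$ for a torus quotient $\sY$. Apply Proposition~\ref{p:GS} to $\sY$, the points above $s$, and the integer $l+1$. By Lemma~\ref{l:occurs}, after another harmless extension and after shrinking $S$ around $s$, the sheaf $N$ occurs in
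\[
K':=H(Y)\{j\}[l],
\]
where $Y$ is smooth and projective of pure relative dimension, say $e$. We now regard $Y$ as a scheme over the base before the field extensions. By \S\ref{sss:ext}, $N$ occurs in $K'$ over the original field $k$.

\subsection{Dualizing}
The morphism $\Hom(N,-)\to h_{K'}$ is given by a global section $\alpha$ of $\cH^0(K'\otimes N)$. Put $M:=\cH^0(K'^\vee)$. Then $\alpha$ induces a morphism $\bar\alpha:M\to N$. We claim that $\bar\alpha$ has a right inverse.

Consider the sheaves $\cF=\gamma_*J$, where $J$ is an injective $\Lambda$-module. They are injective, and every sheaf embeds into one of them. For such $\cF$ the natural map $h_{K'}(\cF)\to\Hom(M,\cF)$ is bijective, because both groups equal $H^0(K'_\Lambda\otimes J)$. So the retraction $h_{K'}\to\Hom(N,-)$ gives maps
\[
r_\cF:\Hom(M,\cF)\to\Hom(N,\cF),
\]
which are functorial in such $\cF$ and satisfy $r_\cF(\psi\circ\bar\alpha)=\psi$.

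Choose an exact sequence $0\to M\overset\iota\to\cF^0\to\cF^1$ with $\cF^0,\cF^1$ of this type. By functoriality, $r_{\cF^0}(\iota)$ factors through a morphism $\beta:N\to M$. Every morphism $M\to\cF$ extends to $\cF^0$, so $r_\cF$ is composition with $\beta$. Taking for $\psi$ an embedding of $N$, we get $\bar\alpha\beta=\operatorname{id}_N$. This proves the claim.

Finally, we use Poincar\'e duality. The syntomic class of the diagonal \cite[Thm.~1.4]{Ta} defines a morphism $H(Y)^\vee\to H(Y)\{e\}[2e]$. Its pullback to $T$ is the duality isomorphism of \cite[Thm.~1.2]{Ta} for the prism $(W(R),(p))$, so it is an isomorphism. Thus
\[
M=\cH^{2e-l}(H(Y)\{e-j\}),
\]
and $\beta$, $\bar\alpha$, $\alpha$ have the properties stated in the theorem. \qed

\appendix
\section{Godeaux--Serre approximation of torus quotients}\label{s:GS}
\subsection{The statement}

\begin{prop}\label{p:GS}
Let $\sY=[D/\TT]$ be a torus quotient, $\Sigma\subset S$ a finite set of closed points, and $l$ an integer. After a harmless extension of $k$, and over a neighborhood of the preimage of $\Sigma$, there is a morphism $Y\to\sY$ such that $Y$ is smooth and projective over $S$ of pure relative dimension, and the cone of $H(\sY)\to H(Y)$ has amplitude $\ge l$, up to adding a direct summand to $H(\sY)$.
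\end{prop}

More precisely, we construct $Y\to\sY_1\to\sY$, where the second morphism has a section and the cone of $H(\sY_1)\to H(Y)$ has amplitude $\ge l$. Both cases of Lemma~\ref{l:occurs}(i) then apply.

\subsection{The proof}
Let $\chi_1,\dots,\chi_r$ be a basis of the characters of $\TT$, and let $\chi_0$ be the trivial character. Put $V_M:=\bigoplus_{a=0}^r\chi_a^{\oplus M}$. Call a vector \emph{full} if all its $r+1$ components are nonzero. The vectors which are not full form a subset of codimension $M$. The line spanned by a full vector has trivial stabilizer in $\TT$. All dimensions below are relative to $S$.

\subsubsection{Making the stabilizers finite}
Put $\sY_1:=[(D\times\BP(V_M))/\TT]$. The projection $\sY_1\to\sY$ has a section because $\TT$ has a fixed point in $\BP(V_M)$.

The torus $\TT\times\BG_m$ acts on $D\times V_M$, with invariants $\cO_Z$. The weights of the coordinates on $V_M$ form a basis of its character lattice. The $\cO_Z$-algebra of functions on $D\times V_M$ is generated by homogeneous elements with finitely many weights. Choose a positive combination $\theta$ of the basis which lies in no proper subspace spanned by these weights.

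Then every $\theta$-semistable point has finite stabilizer, and every point whose vector is full is semistable. The quotient of the semistable locus is an open substack $\sQ\subset\sY_1$. Its coarse space $Q$ is the relative $\Proj$ over $Z$ of the algebra of $\theta$-semi-invariants. So $Q$ is projective over $S$.

The complement of $\sQ$ has codimension $\ge M$ in each fiber over $S$. By \S\ref{sss:tori}, the vanishing of local cohomology below the codimension, and Lemma~\ref{l:test}, the cone of $H(\sY_1)\to H(\sQ)$ has amplitude $\ge M-1$. We fix $M>\max(l,0)$.

\subsubsection{Removing the stabilizers}
Let $\sQ'\to\sQ$ be the projective bundle associated with $V_{M'}$, and let $e$ be its fiber dimension. The coarse space $Q'$ of $\sQ'$ is the relative GIT quotient over $Q$, so it is projective over $S$. The lines spanned by full vectors form an open substack of $\sQ'$ which is a smooth $S$-scheme and is open in $Q'$. Its complement has codimension $\ge M'$ in each fiber.

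Embed $Q'$ into a projective space over $S$, and intersect it with
\[
c:=\dim Q'-M'+1
\]
hyperplanes with constant coefficients. By Bertini's theorem and \S\ref{sss:ext}, we can choose them over a harmless extension of $k$ so that, above $\Sigma$, the intersection is transversal and lies in this open subscheme. By properness, the same is true over a neighborhood of the preimage of $\Sigma$.

We get a smooth projective scheme $Y\subset\sQ'$. It is the zero locus of a regular section of $\cL^{\oplus c}$, where $\cL$ has positive degree on the fibers of $\sQ'\to\sQ$.

\subsubsection{The Lefschetz estimate}
Use the conormal sequence of $Y$ and the Koszul resolution of $\cO_Y$. They show that the cone of $\Hdg(\sQ')\to\Hdg(Y)$ is, in weight $a$, a finite extension of complexes
\[
R\Gamma\big(\sQ',\textstyle\bigwedge^{a-b}L_{\sQ'/S}\otimes\cL^{-b-b'}\big)[b+b'-a],
\]
where $0\le b\le a$, $0\le b'\le c$ and $b+b'>0$.

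The complex $\bigwedge^{a-b}L_{\sQ'/S}$ is a finite extension of sheaves $\Omega^i_{\sQ'/\sQ}$, tensored with pullbacks of vector bundles on $\sQ$ and placed in degrees $\ge0$. By Bott's formula, a negative twist of $\Omega^i_{\BP^e}$ has cohomology only in degree $e$. So the complexes above have amplitude at least
\[
e-c=M'-1-\dim Q .
\]
For large $M'$ this is $\ge l$. Lemma~\ref{l:test} finishes the proof. \qed

\end{document}
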